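\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate,1]{label={\upshape(\roman*)}}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ho}{\mathfrak{h}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\allone}{\mathbf{1}}
\newcommand{\tx}{\tilde{x}}
\newcommand{\ty}{\tilde{y}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Optimal degree bounds in Hoffman's theory]{Optimal degree bounds in Hoffman's theory of graphs with bounded smallest eigenvalue}
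\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\subjclass[2020]{05C50, 05C22, 15A69, 05C35}

\begin{abstract}
We show that a graph with smallest eigenvalue at least $-\lambda$, whose average degree $d$ exceeds a constant multiple of $\lambda^4$, has an almost complete subgraph on about $d/\lambda$ vertices. We also show that every graph with smallest eigenvalue at least $-\lambda$ is the slim subgraph of a Hoffman graph whose quasi-cliques cover all but $O(\lambda^5)$ of the edges at each vertex. Both bounds are best possible up to a constant factor. For signed graphs, the same statements hold with $\lambda^6$ and $\lambda^7$. It follows that a $K_t$-free graph with $m$ edges has a cut of size $m/2+m^{5/8-o(1)}$. The proof is based on an operator form of the strong subadditivity of entropy, which takes the place of Ramsey's theorem.
\end{abstract}

\maketitle

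\section{Introduction}

Let $N$ be a $(0,1)$-matrix with $\lambda$ ones in each column, any two columns having at most one common $1$. Then
\[A=N^\top N-\lambda I\]
is the adjacency matrix of a graph with smallest eigenvalue $\lambda_{\min}\geq-\lambda$. The rows of $N$ partition the edges of this graph into cliques, with at most $\lambda$ cliques through each vertex. In particular, if the average degree is $d$, then there is a clique with more than $d/\lambda$ vertices. For $\lambda=2$ these graphs are the line graphs, and Cameron, Goethals, Seidel and Shult \cite{CGSS} used root systems to classify all graphs with $\lambda_{\min}\geq-2$.

No such classification is available for general $\lambda$. Hoffman \cite{H73,H77} discovered, however, that large degrees force a structure similar to the one above. Woo and Neumaier \cite{WN} expressed this in the language of Hoffman graphs, in which large cliques are replaced by fat vertices. The first case is the following theorem, due to Hoffman for graphs and to Gavrilyuk, Munemasa, Sano and Taniguchi for signed graphs.

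\begin{theorem}[{\cite{H77,GMST}}]\label{thm:H}
For each $\lambda\in[1,2)$, every connected signed graph with $\lambda_{\min}\geq-\lambda$ and sufficiently large minimum degree is switching equivalent to a complete graph.
\end{theorem}

A structure theorem valid for every $\lambda$ was proved by Kim, Koolen and Yang \cite{KKY}, and the theory was extended to signed graphs by Cao, Koolen, Liu and Yang \cite{CKLY}. The arguments of \cite{H77,KKY} rely on Ramsey's theorem, and the weakness of the resulting degree bounds is pointed out in \cite{GMST}. This leaves a basic question: how large must the degree be, in terms of $\lambda$, for Hoffman's structure to appear?

Polynomial bounds were obtained by Jin, Milojevi\'c, Tomon and Zhang \cite{JMTZ}, who showed that $|\lambda_{\min}|\leq d^\gamma$ forces a clique of size $d^{1-O(\gamma)}$ when $\gamma$ is small. For dense graphs the right exponent is known. Sharpening another result of \cite{JMTZ}, Yip \cite{Yip} proved that an $n$-vertex graph which differs in at least $\ep n^2$ edges from every disjoint union of cliques has $|\lambda_{\min}|\geq c(\ep)n^{1/4}$. This is optimal by a construction of de Caen \cite{dC}. The exponent $1/4$ has also been reached in Chowla's cosine problem, which concerns Cayley graphs of $\Z$ \cite{Sh}. For general sparse graphs, the method of \cite{JMTZ,Yip} passes repeatedly to dense neighborhoods, and loses in the exponent.

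In this paper, we answer the question for all graphs, up to a constant factor. A set $Q$ of vertices of a graph is an \textbf{$\ep$-clique} if it spans at least $(1-\ep)|Q|^2/2$ edges. In a signed graph, we require this number of positive minus negative edges after a suitable switching.

\begin{theorem}\label{thm:avg}
There is an absolute constant $\kappa$ with the following property. Let $\lambda\geq1$ and $0<\ep<1$. If a graph with $\lambda_{\min}\geq-\lambda$ has average degree
\[d\geq(\kappa/\ep)^{32}\lambda^4,\]
then it has an $\ep$-clique with at least $(1-\ep)d/\lambda$ vertices. The same holds for signed graphs with $\lambda^6$ in place of $\lambda^4$.
\end{theorem}

For the structure around an individual vertex, the threshold is different (see Section~\ref{sec:pre} for the definitions).

\begin{theorem}\label{thm:loc}
There is an absolute constant $\kappa$ with the following property. Let $\lambda\geq1$, and let $S$ be a signed graph with adjacency matrix $A$ and $\lambda_{\min}(S)\geq-\lambda$. Then $S$ is the slim subgraph of a Hoffman signed graph $\Ho$, unsigned if $S$ is unsigned, whose incidence matrix $C$ satisfies the following conditions.
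\begin{enumerate}
\item\label{h1} Every fat vertex $f$ has at least $2000\lambda^4$ neighbors. For every slim vertex $u$, we have $A_{uv}=C_{uf}C_{vf}$ for all but at most $5\lambda^2$ neighbors $v$ of $f$.
\item\label{h2} Every slim vertex has at most $\lceil\lambda\rceil$ fat neighbors, and two fat vertices have at most $20\lambda^2$ common neighbors.
\item\label{h3} Every slim vertex $u$ has at most $\kappa\lambda^7$ slim neighbors which have no fat neighbor in common with $u$. If $S$ is unsigned, then there are at most $\kappa\lambda^5$ of them.
\end{enumerate}
\end{theorem}

In particular, the absolute row sums of $A-CC^\top$ are $O(\lambda^5)$ for a graph, and every vertex of degree greater than $\kappa\lambda^5$ has a fat neighbor. We show in Section~\ref{sec:ex} that the orders $\lambda^4$ and $\lambda^5$ are best possible. We do not know whether the exponents $6$ and $7$ are best possible for signed graphs.

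Theorem~\ref{thm:avg} also has consequences for genuine cliques and for maximum cuts.

\begin{corollary}\label{cor:cut}
There is an absolute constant $c>0$ such that every graph with at least one edge and average degree $d$ has a clique with at least $cd/|\lambda_{\min}|^4$ vertices. For fixed $t$, every $K_t$-free graph with $m$ edges has a cut with at least $m/2+m^{5/8-o(1)}$ edges.
\end{corollary}

The best previous exponent in the second statement is $0.614$ (or $0.616$ after numerical optimization), due to Yip \cite{Yip}, who identified $5/8$ as the limit of his method.

As in \cite{RST,JMTZ,Yip}, we start from the entrywise products of the matrix $A+\lambda I$ with itself. We use them in a different way. They define a tensor of order three, and in Section~\ref{sec:scale} we show that this tensor essentially couples only nearly equal eigenvalues. The tool for this is an operator inequality of Lin, Kim and Hsieh \cite{LKH}. In Section~\ref{sec:proof}, each narrow range of eigenvalues yields a family of almost commuting matrices, from which we read off the $\ep$-cliques. Theorem~\ref{thm:loc} and Corollary~\ref{cor:cut} are proved in Section~\ref{sec:fat}.

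\section{Preliminaries}\label{sec:pre}

A \textbf{signed graph} $S$ on a vertex set $V$ is given by a symmetric $(0,\pm1)$-matrix $A$ with zero diagonal. It is \textbf{unsigned} if $A$ has no negative entry. Degrees refer to the underlying graph. \textbf{Switching} replaces $A_{uv}$ by $s_us_vA_{uv}$, where $s\in\{\pm1\}^V$. Thus a nonempty set $Q\subseteq V$ is an $\ep$-clique if and only if
\[\sum_{u,v\in Q}s_us_vA_{uv}\geq(1-\ep)|Q|^2\]
for some signs $s_v$.

A \textbf{Hoffman signed graph} is a signed graph whose vertices are labeled slim or fat, such that the fat vertices are pairwise non-adjacent and none of them is isolated. The \textbf{slim subgraph} is induced on the slim vertices. The \textbf{incidence matrix} $C$ is the slim-versus-fat block of the adjacency matrix. The neighborhood of a fat vertex is called a \textbf{quasi-clique}.

We write $|x|$ for the Euclidean norm of a vector and $\|Z\|$ for the Frobenius norm of a matrix or tensor. The entrywise product is denoted by $\circ$, and the positive semidefinite order by $\preceq$. All implied constants are absolute.

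Let $S$ have $n$ vertices, average degree $d$, and $\lambda_{\min}(S)\geq-\lambda$, where $\lambda\geq1$. Then $M=A+\lambda I$ is the Gram matrix of vectors $x_v$ $(v\in V)$. For every nonempty $B\subseteq V$ and all signs $s_v$, we have
\begin{equation}\label{mean}
\Big|\frac1{|B|}\sum_{v\in B}s_vx_v\Big|^2\leq1+\frac{\lambda}{|B|}.
\end{equation}

In the rest of this section and in Sections~\ref{sec:scale} and~\ref{sec:proof}, we assume that $M$ is positive definite. We treat two cases simultaneously:
\[p=1,\ Y=M\quad\text{($S$ unsigned)},\qquad p=2,\ Y=M\circ M\quad\text{($S$ arbitrary)}.\]
In both cases $Y$ is positive definite, with diagonal entries $\lambda^p$. Put
\[\Lambda=\lambda^{2p+2}.\]
Since the off-diagonal entries of $M$ are $0,\pm1$, and are $0,1$ when $p=1$, we have
\begin{equation}\label{had}
\begin{gathered}
M\circ Y=M+\alpha I,\qquad M\circ M\circ M=M+\alpha_1I,\\
M\circ Y\circ Y=M+\alpha_2I,\\
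M\circ M=Y+\beta I,\qquad M\circ M\circ Y=Y+\beta_1I.
\end{gathered}
\end{equation}
Here $\alpha=\lambda^{p+1}-\lambda$, $\alpha_1=\lambda^3-\lambda$ and $\alpha_2=\lambda^{2p+1}-\lambda$ lie in $[0,\Lambda/\lambda]$, while $\beta=\lambda^2-\lambda^p$ and $\beta_1=\lambda^{p+2}-\lambda^p$ lie in $[0,\Lambda/\lambda^p]$.

Let $\mu_1,\dots,\mu_n$ and $\nu_1,\dots,\nu_n$ be the eigenvalues of $M$ and $Y$, respectively. Then $\sum\mu_a=n\lambda$, $\sum\nu_i=n\lambda^p$ and $\sum\mu_a^2=nd+n\lambda^2$. Let $H$ and $H'$ be two copies of $\R^n$. Choose vectors $x_v\in H$ and $y_v\in H'$ with Gram matrices $M$ and $Y$ such that
\[\sum_vx_vx_v^\top=\diag(\mu_a),\qquad\sum_vy_vy_v^\top=\diag(\nu_i).\]
We index the coordinates of $H$ by $a,b,c$, and those of $H'$ by $i,j,k$. For $t\in\R$, we have
\begin{equation}\label{coord}
\begin{gathered}
\sum_{u,v}(M+tI)_{uv}\,x_ux_v^\top=\diag\big(\mu_a(\mu_a+t)\big),\\
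\sum_a\frac{x_u(a)x_v(a)}{\mu_a}=\delta_{uv},
\end{gathered}
\end{equation}
and similarly for $Y$, $y_v$ and $\nu_i$.

Define
\[T(a,i,c)=\sum_vx_v(a)\,y_v(i)\,x_v(c).\]
Let $T_i=T(\cdot,i,\cdot)$, which is a symmetric matrix and also an element of $H\otimes H$. Let $T^a=T(a,\cdot,\cdot)\in H'\otimes H$. By \eqref{had} and \eqref{coord},
\begin{equation}\label{orth}
\langle T^a,T^c\rangle=\delta_{ac}\,\mu_a(\mu_a+\alpha),\qquad
\langle T_i,T_j\rangle=\delta_{ij}\,\nu_i(\nu_i+\beta).
\end{equation}
We also need two tensors of order four. By \eqref{coord}, they factor through $T$:
\begin{equation}\label{fact}
\begin{aligned}
\psi&=\sum_vx_v\otimes x_v\otimes x_v\otimes x_v=\sum_i\nu_i^{-1}\,T_i\otimes T_i,\\
\chi&=\sum_vy_v\otimes x_v\otimes y_v\otimes x_v=\sum_a\mu_a^{-1}\,T^a\otimes T^a.
\end{aligned}
\end{equation}
Each of $\|T\|^2$, $\|\psi\|^2$ and $\|\chi\|^2$ lies between $nd$ and $nd+n\Lambda$.

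The \textbf{marginal} of a tensor at one position is the matrix obtained by contracting the tensor with itself at all other positions. By \eqref{had} and \eqref{coord}, the marginals are
\begin{equation}\label{marg}
\begin{aligned}
&\diag\big(\mu_a(\mu_a+\alpha_1)\big)&&\text{for $\psi$, at each position,}\\
&\diag\big(\mu_a(\mu_a+\alpha_2)\big)&&\text{for $\chi$, at positions $2$ and $4$,}\\
&\diag\big(\nu_i(\nu_i+\beta_1)\big)&&\text{for $\chi$, at positions $1$ and $3$.}
\end{aligned}
\end{equation}

\section{Separation of eigenvalues}\label{sec:scale}

In this section, we put $f(t)=t/(1+t)$. The next lemma is a form of the operator inequality in \cite{LKH}, and we include its proof. We denote by $\tr_2$ the partial trace over $H_2$.

\begin{lemma}\label{lem:LKH}
Let $H_1,H_2,H_3$ be Euclidean spaces. Let $\Phi$ and $\Psi$ be positive semidefinite operators on $H_1\otimes H_2$ and $H_2\otimes H_3$, respectively. Suppose that $R=\tr_2\Phi^2$ and $R'=\tr_2\Psi^2$ are invertible. Then
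\[f(\Phi^2\otimes R'^{-1})+f(R^{-1}\otimes\Psi^2)\preceq I\]
on $H_1\otimes H_2\otimes H_3$.
\end{lemma}
\begin{proof}
By continuity, we may assume that $\Phi$ and $\Psi$ are invertible. Put $B=\Phi\otimes R'^{-1/2}$ and $B'=R^{-1/2}\otimes\Psi$. Also put $\Phi_0=\Phi(R^{-1/2}\otimes I)$ and $\Psi_0=\Psi(I\otimes R'^{-1/2})$. In orthonormal coordinates, define
\[U:H_1\to H_1\otimes H_2\otimes H_2,\qquad U':H_3\to H_2\otimes H_2\otimes H_3\]
by
\[U(i',j',z;\,i)=\Phi_0(i',j';\,i,z),\qquad U'(z,j,k;\,k')=\Psi_0(j,k;\,z,k').\]
By the definitions of $R$ and $R'$, these maps are isometries. Moreover,
\[(BB')(i',j',k';\,i,j,k)=\sum_z\Phi_0(i',j';\,i,z)\,\Psi_0(j,k;\,z,k').\]
This means that
\[BB'=(I_{H_1\otimes H_2}\otimes U'^\top)(U\otimes I_{H_2\otimes H_3}).\]
Thus $BB'$ has operator norm at most $1$, that is, $B'^2\preceq B^{-2}$. Therefore
\[I-f(B'^2)=(I+B'^2)^{-1}\succeq(I+B^{-2})^{-1}=f(B^2).\qedhere\]
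\end{proof}

\begin{theorem}\label{thm:scale}
We have
\[\sum_{a,i,c}T(a,i,c)^2\left(\frac{\mu_a^2-\nu_i^2}{\mu_a^2+\nu_i^2}\right)^2=O(n\Lambda).\]
\end{theorem}
\begin{proof}
Put
\[w_{ai}=\sum_cT(a,i,c)^2,\qquad k_{ai}=f(\nu_i^2/\mu_a^2).\]
We have to show that $\sum w_{ai}(1-2k_{ai})^2=O(n\Lambda)$.

First we estimate some error terms. By \eqref{orth}, we have $\sum_iw_{ai}=\mu_a(\mu_a+\alpha)$ and $\sum_aw_{ai}=\nu_i(\nu_i+\beta)$. Hence
\begin{equation}\label{err1}
\sum_{a,i}w_{ai}\Big(\frac{\alpha}{\mu_a}+\frac{\beta}{\nu_i}\Big)=\alpha n\lambda^{p+1}+\beta n\lambda^2\leq2n\Lambda.
\end{equation}
Let
\[e_{ai}=\min\Big\{1,\frac{\Lambda}{\lambda\mu_a}\Big\}+\min\Big\{1,\frac{\Lambda}{\lambda^p\nu_i}\Big\}.\]
Then
\begin{equation}\label{err2}
\sum_{a,i}w_{ai}e_{ai}\leq\Big(\frac\Lambda\lambda+\alpha\Big)\sum_a\mu_a+\Big(\frac\Lambda{\lambda^p}+\beta\Big)\sum_i\nu_i\leq4n\Lambda.
\end{equation}
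Since $0\leq f\leq1$ and $|f(t)-f(t')|\leq|\log(t/t')|$, we have
\begin{equation}\label{err3}
\begin{aligned}
f\Big(\frac{(\nu_i+\beta)^2}{\mu_a(\mu_a+\alpha_1)}\Big)&=k_{ai}+O(e_{ai}),\\
f\Big(\frac{(\mu_a+\alpha)^2}{\nu_i(\nu_i+\beta_1)}\Big)&=1-k_{ai}+O(e_{ai}).
\end{aligned}
\end{equation}

Next we apply Lemma~\ref{lem:LKH} to $\chi$. Subscripts on an operator indicate the positions on which it acts. Let
\[\Psi=\sum_v(y_v\otimes x_v)(y_v\otimes x_v)^\top,\qquad R'=\diag\big(\nu_i(\nu_i+\beta_1)\big).\]
By \eqref{marg}, $R'$ is the partial trace of $\Psi^2$ over $H$. So the operators
\[F'_1=f\big((R'_1)^{-1}\Psi_{32}^2\big),\qquad F'_3=f\big((R'_3)^{-1}\Psi_{12}^2\big)\]
satisfy $F_1'+F_3'\preceq I$. The tensor $\chi$ is invariant under the exchange of positions $1$ and $3$, so
\begin{equation}\label{half}
2\langle\chi,F'_1\chi\rangle\leq\|\chi\|^2.
\end{equation}
By \eqref{fact}, $\chi$ is the sum over $(a,i)$ of the tensors
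\[\mu_a^{-1}\,\mathbf{e}_i\otimes T^a\otimes T(a,i,\cdot),\]
where the three factors occupy the positions $1$, $(3,2)$ and $4$. By \eqref{orth}, these tensors are pairwise orthogonal, with squared norms $(1+\alpha/\mu_a)w_{ai}$. Since $\Psi T^a=(\mu_a+\alpha)T^a$, they are eigenvectors of $F_1'$, and the eigenvalues are given by the second line of \eqref{err3}. Now \eqref{err1}, \eqref{err2} and \eqref{half} imply
\begin{equation}\label{oneside}
\sum_{a,i}w_{ai}(1-2k_{ai})\leq O(n\Lambda).
\end{equation}

Finally we apply Lemma~\ref{lem:LKH} to $\psi$. Let
\[\Phi=\sum_v(x_v\otimes x_v)(x_v\otimes x_v)^\top,\qquad R=\diag\big(\mu_a(\mu_a+\alpha_1)\big),\]
and define
\[F_1=f(R_1^{-1}\Phi_{23}^2),\qquad F_2=f(R_2^{-1}\Phi_{13}^2),\qquad F_3=f(R_3^{-1}\Phi_{12}^2).\]
The operator $\Phi$ is symmetric in its two positions. So the lemma applies to each pair, and $Z_{rs}=I-F_r-F_s$ satisfies $0\preceq Z_{rs}\preceq I$ for $r\neq s$.

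As before, $\psi$ is the sum of the pairwise orthogonal tensors $\nu_i^{-1}\mathbf{e}_a\otimes T_i\otimes T(a,i,\cdot)$, with squared norms $(1+\beta/\nu_i)w_{ai}$. They are eigenvectors of $F_1$, and the eigenvalues are given by the first line of \eqref{err3}. Since $\psi$ is symmetric, it follows that
\begin{equation}\label{law}
\langle\psi,g(F_r)\psi\rangle=\sum_{a,i}w_{ai}\,g(k_{ai})+O(n\Lambda)\qquad(r=1,2,3)
\end{equation}
for $g(t)=1-2t$ and for $g(t)=(1-2t)^2$. By \eqref{oneside} and \eqref{law},
\[\|Z_{rs}\psi\|^2\leq\langle\psi,Z_{rs}\psi\rangle=O(n\Lambda).\]
Since
\[I-2F_1=Z_{12}+Z_{13}-Z_{23},\]
we obtain $\|(I-2F_1)\psi\|^2=O(n\Lambda)$. The result follows from \eqref{law}.
\end{proof}

\section{Proof of Theorem~\ref{thm:avg}}\label{sec:proof}

Throughout this section, $\sigma>0$ is smaller than a suitable absolute constant, and $\eta=\sigma^4$. For a unit vector $w\in H$, we put
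\[Q(w)=\{v\in V\mid|\langle w,x_v\rangle|\geq1-\sigma\}.\]

\begin{lemma}\label{lem:meet}
If $|Q(w)\cap Q(w')|>2\lambda/\sigma$, then $|\langle w,w'\rangle|\geq1-6\sigma$.
\end{lemma}
\begin{proof}
Replacing $w'$ by $-w'$ if necessary, we find $B\subseteq Q(w)\cap Q(w')$ with $|B|>\lambda/\sigma$ on which $\langle w,x_v\rangle$ and $\langle w',x_v\rangle$ have the same sign $s_v$. Let $m$ be the mean of $s_vx_v$ over $B$. By \eqref{mean}, we have $|m|^2\leq1+\sigma$. So $|m-w|^2\leq3\sigma$ and $|m-w'|^2\leq3\sigma$, and hence $|w-w'|^2\leq12\sigma$.
\end{proof}

\begin{definition}\label{df:win}
A \textbf{window} of height $\theta$ and rank $\rho\geq1$ is a pair $(K,K')$ of sets of coordinates of $H$ and $H'$, with $|K|=\rho$, such that
\[\mu_a,\nu_i\in[(1-\eta)\theta,\ \theta-\lambda^{2p+1}]\qquad(a\in K,\ i\in K').\]
The window is \textbf{full} if
\[\sum_{a,c\in K}\sum_{i\in K'}T(a,i,c)^2\geq(1-\eta)\theta^2\rho.\]
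A unit vector $w\in H$ supported on $K$ is \textbf{peaked} if
\[\sum_v\langle w,x_v\rangle^4\geq(1-8\sigma^2)\theta.\]
\end{definition}

Note that $\lambda^3\leq\lambda^{2p+1}\leq\eta\theta$ for every window. Until the end of the proof of Proposition~\ref{prop:win}, we fix a full window.

\begin{lemma}\label{lem:peak}
Let $w$ be a unit vector supported on $K$.
\begin{enumerate}
\item\label{p1} We have $\sum_v\langle w,x_v\rangle^4\leq(1+4\sigma^2)\theta$.
\item\label{p2} If $w$ is peaked, then $Q(w)$ is a $3\sigma$-clique, and $|Q(w)|=(1+O(\sigma))\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $F(v)=\langle w,x_v\rangle$. Then $\sum_vF(v)^2\leq\theta$ and $F(v)^2\leq\lambda$. Let $B$ be the set on which $|F|\geq1+\sigma^2$. By \eqref{mean}, we have $|B|\leq\lambda/(2\sigma^2)$, so
\[\sum_{v\in B}F(v)^4\leq\frac{\lambda^3}{2\sigma^2}\leq\sigma^2\theta.\]
Put $Q=Q(w)$ and $X=\sum_{v\notin Q}F(v)^2$. Splitting the sum over $B$, $Q\setminus B$ and $V\setminus Q$, we obtain
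\[\sum_vF(v)^4\leq\sigma^2\theta+(1+3\sigma^2)(\theta-X)+(1-\sigma)X\leq(1+4\sigma^2)\theta-\sigma X.\]
This proves \ref{p1}.

If $w$ is peaked, then the same inequality gives $X\leq12\sigma\theta$. Hence
\[(1+\sigma^2)^4|Q|\geq\sum_{v\in Q\setminus B}F(v)^4\geq(1-9\sigma^2-12\sigma)\theta.\]
Also $(1-\sigma)^2|Q|\leq\theta$. Let $s_v$ be the sign of $F(v)$. Then $|\sum_{v\in Q}s_vx_v|\geq(1-\sigma)|Q|$, so
\[\sum_{u,v\in Q}s_us_vA_{uv}\geq(1-2\sigma)|Q|^2-\lambda|Q|\geq(1-3\sigma)|Q|^2.\qedhere\]
\end{proof}

Let $\tx_v$, $\ty_v$, $\tilde\psi$ and $\tilde\chi$ be the restrictions of $x_v$, $y_v$, $\psi$ and $\chi$ to the coordinates in $K$ and $K'$. For $i\in K'$ and $z\in\R^{K'}$, define the symmetric $\rho\times\rho$ matrices
\begin{equation}\label{ti}
t_i=\frac1\theta\sum_v\ty_v(i)\,\tx_v\tx_v^\top,\qquad t(z)=\sum_{i\in K'}z(i)\,t_i.
\end{equation}
Thus $\theta t_i$ is a principal submatrix of $T_i$. By \eqref{orth}, \eqref{marg} and Definition~\ref{df:win}, we have
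\begin{gather}
\sum_it_i^2\preceq I,\qquad\|t(z)\|\leq|z|,\qquad\tr\sum_it_i^2\geq(1-\eta)\rho,\label{tbound}\\
\|\tilde\psi\|^2\leq\theta^2\rho,\qquad\|\tilde\chi\|^2\leq\theta^2\rho.\label{fourbound}
\end{gather}
In particular, for every $\rho\times\rho$ matrix $Z$,
\begin{equation}\label{contr}
\sum_i\|t_iZ\|^2\leq\|Z\|^2,\qquad\sum_i\|Zt_i\|^2\leq\|Z\|^2.
\end{equation}

\begin{lemma}\label{lem:comm}
We have $\sum_{i,j,k}\tr\big((t_it_jt_k)^2\big)\geq(1-39\eta)\rho$.
\end{lemma}
\begin{proof}
We first show that the matrices $t_i$ almost commute. Regard $G=\tilde\chi/\theta$ as an operator on $\R^{K'}\otimes\R^K$. Its entry $G(i,a;j,c)$ is symmetric in $i$ and $j$. Let
\[G_0(i,a;j,c)=\sum_{b\in K}t_i(a,b)\,t_j(c,b)=(t_it_j)(a,c).\]
In the expansion \eqref{fact} of $\chi$, every term is positive semidefinite, and $\mu_b\leq\theta$ for $b\in K$. Keeping only the terms with $b\in K$, we see that $G\succeq G_0\succeq0$. Moreover,
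\[\|G_0\|=\Big\|\sum_it_i^2\Big\|\geq(1-\eta)\sqrt\rho\]
by \eqref{tbound}. Since $\langle G_0,G-G_0\rangle\geq0$, it follows from \eqref{fourbound} that
\[\|G-G_0\|^2\leq\|G\|^2-\|G_0\|^2\leq2\eta\rho.\]
The symmetry of $G$ now gives
\[\sum_{i,j}\|t_it_j-t_jt_i\|^2\leq8\eta\rho.\]
A product of three factors is reversed by three adjacent transpositions. By \eqref{contr} and the triangle inequality,
\begin{equation}\label{rev}
\sum_{i,j,k}\|t_it_jt_k-t_kt_jt_i\|^2\leq72\eta\rho.
\end{equation}

Let $\mathcal{T}(Z)=\sum_it_iZt_i$. If $0\preceq Z\preceq I$, then \eqref{tbound} gives $0\preceq\mathcal{T}(Z)\preceq I$ and
\[\tr\mathcal{T}(Z)=\tr Z-\tr\big((I-\mathcal{T}(I))Z\big)\geq\tr Z-\eta\rho.\]
Hence
\[\sum_{i,j,k}\|t_it_jt_k\|^2=\tr\mathcal{T}^3(I)\geq(1-3\eta)\rho.\]
Since $\tr Z^2=\|Z\|^2-\frac12\|Z-Z^\top\|^2$ for every real matrix $Z$, the result follows from \eqref{rev}.
\end{proof}

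\begin{proposition}\label{prop:win}
There is a set $W$ of peaked vectors with
\[(1-O(\sigma))\rho\leq|W|\leq\rho\]
such that $|Q(w)\cap Q(w')|\leq2\lambda/\sigma$ for distinct $w,w'\in W$.
\end{proposition}
\begin{proof}
For $u,v\in V$, define
\[g_{uv}=t(\ty_v)\,\tx_u,\qquad h_{uv}=(\tx_u^\top t_k\tx_v)_{k\in K'},\qquad\Gamma_{uv}=g_{uv}^\top\,t(h_{uv})\,g_{vu}.\]
We estimate three sums over all ordered pairs $(u,v)$.

First, $\sum g_{uv}g_{uv}^\top=\sum_i\nu_i\,t_i\diag(\mu_a)_{a\in K}\,t_i$. By \eqref{tbound},
\begin{equation}\label{s1}
\sum_{u,v}g_{uv}g_{uv}^\top\preceq\theta^2I,\qquad(1-\eta)^3\theta^2\rho\leq\sum_{u,v}|g_{uv}|^2\leq\theta^2\rho.
\end{equation}

Second, we have
\[\Gamma_{uv}=\sum_{i,j,k}\ty_u(i)\,\ty_v(j)\,(\tx_u^\top t_jt_kt_i\tx_v)(\tx_v^\top t_k\tx_u).\]
By \eqref{ti} and Lemma~\ref{lem:comm},
\begin{equation}\label{s2}
\sum_{u,v}\Gamma_{uv}=\theta^2\sum_{i,j,k}\tr\big((t_it_jt_k)^2\big)\geq(1-39\eta)\theta^2\rho.
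\end{equation}

Third, consider the maps $\mathcal{T}(Z)=\sum_kt_kZt_k$ and $\mathcal{S}(Z)=(\tr(t_it_jZ))_{i,j\in K'}$. Both are contractions for the Frobenius norm. Indeed, let $Z'$ be a matrix of the appropriate size, with rows $z_i'$. By \eqref{tbound}, \eqref{contr} and the Cauchy--Schwarz inequality,
\begin{align*}
\langle Z',\mathcal{T}(Z)\rangle&=\sum_k\langle t_kZ',Zt_k\rangle\leq\|Z'\|\,\|Z\|,\\
\langle Z',\mathcal{S}(Z)\rangle&=\sum_i\langle t(z'_i),Zt_i\rangle\leq\|Z'\|\,\|Z\|.
\end{align*}
Now
\[|g_{vu}|^2=\langle\ty_u\ty_u^\top,\mathcal{S}(\tx_v\tx_v^\top)\rangle,\qquad|h_{uv}|^2=\langle\tx_u\tx_u^\top,\mathcal{T}(\tx_v\tx_v^\top)\rangle.\]
The sum of the products of these two numbers is the inner product of $(\mathcal{S}\otimes\mathcal{T})\tilde\psi$ with $\tilde\chi$, the positions of $\tilde\chi$ being reordered. By \eqref{fourbound},
\begin{equation}\label{s3}
\sum_{u,v}|g_{vu}|^2|h_{uv}|^2\leq\theta^2\rho.
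\end{equation}

By \eqref{tbound}, we have $\Gamma_{uv}\leq|g_{uv}|\,|g_{vu}|\,|h_{uv}|$. So the numbers
\[\Delta_{uv}=|g_{uv}|^2+|g_{vu}|^2|h_{uv}|^2-2\Gamma_{uv}\]
are nonnegative, and by \eqref{s1}--\eqref{s3} their sum is at most $78\eta\theta^2\rho$. Call $(u,v)$ good if $g_{uv}\neq0$ and $\Delta_{uv}\leq\sigma^2|g_{uv}|^2$. Then
\begin{equation}\label{goodmass}
\sum_{(u,v)\text{ good}}|g_{uv}|^2\geq(1-O(\sigma^2))\theta^2\rho.
\end{equation}

Let $(u,v)$ be good. Put $P=|g_{uv}|$ and $P'=|g_{vu}|\,|h_{uv}|$. Then
\[(P-P')^2+2(PP'-\Gamma_{uv})\leq\sigma^2P^2.\]
Hence $P'\geq P/2$ and $\Gamma_{uv}\geq(1-\sigma^2)PP'$. Let $w$, $w'$ and $z$ be the unit vectors in the directions of $g_{uv}$, $g_{vu}$ and $h_{uv}$. By \eqref{ti} and H\"older's inequality,
\begin{align*}
(1-\sigma^2)\theta&\leq\sum_{q\in V}\langle w,\tx_q\rangle\langle w',\tx_q\rangle\langle z,\ty_q\rangle\\
&\leq\Big(\sum_q\langle w,\tx_q\rangle^4\Big)^{1/4}\Big(\sum_q\langle w',\tx_q\rangle^4\Big)^{1/4}\theta^{1/2}.
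\end{align*}
Applying Lemma~\ref{lem:peak}\ref{p1} to $w'$, we see that $w$ is peaked.

Among the directions of $g_{uv}$ for good pairs, choose a maximal set $W$ such that the sets $Q(w)$ pairwise meet in at most $2\lambda/\sigma$ vertices. By Lemma~\ref{lem:peak}\ref{p2}, we have $|Q(w)|>2\lambda/\sigma$ for peaked $w$. So, by maximality and Lemma~\ref{lem:meet}, each good pair satisfies $|\langle w,g_{uv}\rangle|\geq(1-6\sigma)|g_{uv}|$ for some $w\in W$. By \eqref{s1},
\[(1-6\sigma)^2\sum_{(u,v)\text{ good}}|g_{uv}|^2\leq\sum_{w\in W}\sum_{u,v}\langle w,g_{uv}\rangle^2\leq\theta^2|W|.\]
Together with \eqref{goodmass}, this gives $|W|\geq(1-O(\sigma))\rho$. If $|W|>\rho$, we discard the surplus vectors.
\end{proof}

The following theorem is a more precise form of Theorem~\ref{thm:avg}.

\begin{theorem}\label{thm:family}
Suppose $\lambda_{\min}(S)>-\lambda$ and $d\geq\sigma^{-32}\lambda^{2p+2}$. Then $S$ has a family $\cQ$ of $3\sigma$-cliques satisfying the following conditions:
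\begin{enumerate}
\item every $Q\in\cQ$ has at least $\sigma^8d/(2\lambda)$ vertices;
\item distinct members of $\cQ$ have at most $2\lambda/\sigma$ common vertices;
\item $\sum_{Q\in\cQ}|Q|^2\geq(1-O(\sigma))nd$ and $\sum_{Q\in\cQ}|Q|\leq(1+O(\sigma))n\lambda$.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $\gamma=\sigma^8=\eta^2$, so that $\Lambda\leq\gamma^4d$. Choose $\xi\in[0,1)$ uniformly at random, and partition $(0,\infty)$ into the intervals $[\ell,e^\gamma\ell)$, where $\ell=e^{\gamma(r+\xi)}$ and $r\in\Z$. The probability that $\mu_a$ and $\nu_i$ lie in different intervals is
\[\min\Big\{1,\frac{|\log(\mu_a/\nu_i)|}{\gamma}\Big\}\leq\frac2\gamma\,\big|\tanh\log(\mu_a/\nu_i)\big|=\frac2\gamma\left|\frac{\mu_a^2-\nu_i^2}{\mu_a^2+\nu_i^2}\right|.\]
We use Theorem~\ref{thm:scale}, the Cauchy--Schwarz inequality, and the symmetry of $T$ in $a$ and $c$. For some $\xi$, the sum of $T(a,i,c)^2$ over the triples for which $\mu_a,\nu_i,\mu_c$ are not in one interval is
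\[O\big(\gamma^{-1}\sqrt{n\Lambda\cdot nd}\,\big)=O(\gamma nd).\]
Fix such a $\xi$.

Discard the intervals with $\ell<\gamma d/\lambda$. By \eqref{orth}, they contribute at most
\[\sum_{\mu_a<2\gamma d/\lambda}\mu_a(\mu_a+\alpha)\leq(2\gamma d/\lambda+\alpha)n\lambda=O(\gamma nd)\]
to $\|T\|^2$. For each remaining interval containing some $\mu_a$, let $K$ and $K'$ index the eigenvalues $\mu_a$ and $\nu_i$ in it, and put $\theta=e^\gamma\ell+\lambda^{2p+1}$. Since $\lambda^{2p+1}\leq\gamma^3\ell$, we have $\theta\leq(1+3\gamma)\ell$. Thus $(K,K')$ is a window of height $\theta$. Summing over these windows, we obtain
\begin{equation}\label{sums}
\sum\theta^2\rho\leq(1+O(\gamma))nd,\qquad\sum\theta\rho\leq(1+3\gamma)n\lambda.
\end{equation}

The restriction of $T$ to one window has squared norm at most $\theta^2\rho$, by \eqref{orth}. These squared norms add up to at least $(1-O(\gamma))nd$. By \eqref{sums}, the windows which are not full satisfy $\eta\sum\theta^2\rho=O(\gamma nd)$. Therefore the full windows satisfy
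\[\sum\theta^2\rho\geq(1-O(\eta))nd.\]

Apply Proposition~\ref{prop:win} to each full window, and let $\cQ$ consist of all the resulting sets $Q(w)$. Vectors from different windows are orthogonal, so Lemma~\ref{lem:meet} bounds the intersections of their sets. The remaining assertions follow from Lemma~\ref{lem:peak}\ref{p2}, the last display and \eqref{sums}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:avg}]
Let $\sigma$ be a sufficiently small constant multiple of $\ep$. If $\kappa$ is large enough, then Theorem~\ref{thm:family} applies with $(1+\sigma)\lambda$ in place of $\lambda$. The largest member of $\cQ$ has at least
\[\frac{\sum|Q|^2}{\sum|Q|}\geq(1-O(\sigma))\frac d\lambda\geq(1-\ep)\frac d\lambda\]
vertices.
\end{proof}

\section{The associated Hoffman signed graph}\label{sec:fat}

In this section, $S$ is a signed graph with $\lambda_{\min}(S)\geq-\lambda$ and $\lambda\geq1$. The vectors $x_v$ have Gram matrix $A+\lambda I$, which may be singular. We first improve the density of an $\ep$-clique. Entrywise cubes were used for a similar purpose in \cite{RST}.

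\begin{lemma}\label{lem:cube}
Every $10^{-3}$-clique $Q$ has a subset $Q'$ with $|Q'|\geq|Q|/3$ such that, after switching,
\begin{equation}\label{defect}
\sum_{v\in Q'\setminus\{u\}}(1-A_{uv})\leq4\lambda^3\qquad(u\in Q').
\end{equation}
\end{lemma}
\begin{proof}
Switch so that $\sum_{u,v\in Q}A_{uv}\geq(1-10^{-3})|Q|^2$. Put $D_{uv}=1-A_{uv}\in\{0,1,2\}$ for $u\neq v$, and $D_{uu}=0$. Delete the vertices whose row sum in $D$ exceeds $|Q|/40$. There remain $N\geq24|Q|/25$ vertices, and we restrict all matrices to them. Let $Nh_u$ be the row sum of $D$ at $u$, and let $\bar h$ be the mean of the $h_u$. Then $h_u\leq1/38$.

The matrix $Z=(I-J/N)(A+\lambda I)(I-J/N)$ is positive semidefinite, and
\[Z_{uv}=-D_{uv}+h_u+h_v-\bar h+(\lambda-1)(\delta_{uv}-1/N).\]
Thus $Z_{uu}\leq\lambda$. For $u\neq v$, we have $Z_{uv}^3\leq-0.8D_{uv}$ if $D_{uv}\geq1$, and $Z_{uv}^3\leq(h_u+h_v)/361$ otherwise. By the Schur product theorem,
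\[0\leq\sum_{u,v}Z_{uv}^3\leq N\lambda^3-\Big(0.8-\frac2{361}\Big)\bar hN^2.\]
Hence $N\bar h\leq2\lambda^3$, and at least half of the $N$ vertices satisfy $Nh_u\leq4\lambda^3$. Let $Q'$ be the set of these vertices.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cut}]
Put $\lambda=|\lambda_{\min}|\geq1$. For the first assertion, we may assume that $d/\lambda^4$ exceeds a large constant. By Theorem~\ref{thm:avg} and Lemma~\ref{lem:cube}, there is a set of at least $d/(6\lambda)$ vertices, each having at most $4\lambda^3$ non-neighbors in the set. Choosing vertices greedily gives a clique of size at least $d/(30\lambda^4)$.

For a $K_t$-free graph with $n$ vertices and $m=nd/2$ edges, this implies
\[n|\lambda_{\min}|\geq n(cd/t)^{1/4}\geq(c/t)^{1/4}m^{5/8},\]
since $d\leq n$. We now use the following theorem of Janzer, Tomon and Yip, as stated in \cite[Section~1.2]{Yip}. Let $0<\tau\leq1$, and suppose that $n|\lambda_{\min}|=\Omega_t(m^\tau)$ for all $K_t$-free graphs. Then every $K_t$-free graph has a cut with at least $m/2+m^{\tau-o(1)}$ edges. Taking $\tau=5/8$ gives the second assertion.
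\end{proof}

\begin{definition}
Put $L=2000\lambda^4$. A \textbf{fat vector} is a vector $c\in\{0,\pm1\}^V$ with $|\supp c|\geq L$ such that, for every $u\in V$, we have $A_{uv}=c_uc_v$ for all but at most $5\lambda^2$ vertices $v\in\supp c$.
\end{definition}

The next two lemmas follow the familiar argument \cite{H73,KKY} that a vertex is adjacent to very few or to almost all vertices of a large clique.

\begin{lemma}\label{lem:fat}
If $Q'$ satisfies \eqref{defect} and $|Q'|\geq L$, then $Q'$ is contained in the support of a fat vector.
\end{lemma}
\begin{proof}
Put $N=|Q'|$, and let $m$ be the mean of $x_v$ over $Q'$. By \eqref{defect}, we have $\langle x_v,m\rangle\geq1-4\lambda^3/N$ for $v\in Q'$. So, by \eqref{mean}, the mean $m_B$ of $x_v$ over a subset $B\subseteq Q'$ satisfies
\[|m_B-m|^2\leq\frac{\lambda}{|B|}+\frac{9\lambda^3}{N}.\]
This is less than $1/(4\lambda)$ if $|B|\geq16\lambda^2$.

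Fix $u\in V$, and split $Q'\setminus\{u\}$ according to the value $t\in\{0,\pm1\}$ of $A_{uv}$. If the part $B$ with value $t$ has at least $16\lambda^2$ vertices, then
\[|t-\langle x_u,m\rangle|=|\langle x_u,m_B-m\rangle|<1/2.\]
So there is exactly one such $t$, and we call it $c_u$. Then $c_u=1$ for $u\in Q'$, and
\[|\langle x_u,m\rangle-c_u|\leq66\lambda^2/N\qquad(u\in V).\]

Now let $u\in V$ and $t\neq c_u$, and suppose that
\[B=\{v\in\supp c\setminus\{u\}\mid c_vA_{uv}=t\}\]
is nonempty. Let $m'$ be the mean of $c_vx_v$ over $B$. Then $\langle x_u,m'\rangle=t$ and $\langle m',m\rangle\geq1-66\lambda^2/N$. By \eqref{mean},
\[0.9^2\leq\langle x_u,m'-m\rangle^2\leq\lambda\Big(\frac\lambda{|B|}+\frac{133\lambda^2}{N}\Big).\]
Hence $|B|\leq2\lambda^2$. Counting both values of $t$ and the vertex $u$ itself, we see that $c$ is a fat vector.
\end{proof}

\begin{lemma}\label{lem:few}
If $c$ and $c'$ are fat vectors with $c'\neq\pm c$, then their supports have at most $20\lambda^2$ common vertices. Every vertex lies in the support of at most $\lceil\lambda\rceil$ fat vectors, counted up to sign.
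\end{lemma}
\begin{proof}
Suppose that $c_v=c'_v\neq0$ for more than $10\lambda^2$ vertices $v$. For each $u$, one of these vertices satisfies $c_uc_v=A_{uv}=c'_uc'_v$. Hence $c=c'$. Applying this also to $-c'$ gives the first assertion.

Let $m_c$ be the mean of $c_vx_v$ over $\supp c$, and put $\xi=31\lambda^2/L$. By definition, $|\langle x_u,m_c\rangle-c_u|\leq11\lambda^2/L$ for all $u$. Together with the first assertion, this gives $|\langle m_c,m_{c'}\rangle|\leq\xi$ for $c'\neq\pm c$. Also $|m_c|^2\leq1+\xi$.

Suppose that $u$ lies in the supports of $t=\lceil\lambda\rceil+1\leq3\lambda$ fat vectors which are distinct up to sign. Applying the Cauchy--Schwarz inequality to $x_u$ and $\sum_cc_um_c$, we obtain
\[t^2(1-\xi)^2\leq\lambda t(1+t\xi).\]
Thus $t\leq\lambda+9\lambda^2\xi<\lambda+1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
Let the columns of $C$ be the fat vectors, one from each pair $\pm c$. If $S$ is unsigned, then no fat vector has entries of both signs, since each sign would occur at most $5\lambda^2$ times. So we may take $C$ to be nonnegative in that case. Condition \ref{h1} holds by definition, and \ref{h2} is Lemma~\ref{lem:few}.

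Let $p=1$ if $S$ is unsigned, and $p=2$ otherwise. Fix $u\in V$, and let $U$ be the set of slim neighbors of $u$ having no fat neighbor in common with $u$. Suppose that $n=|U|>\kappa\lambda^{2p+3}$, where $\kappa$ is large. Let $d$ be the average degree of the signed graph induced on $U$. Then
\[n^2=\Big\langle x_u,\sum_{v\in U}A_{uv}x_v\Big\rangle^2\leq\lambda(nd+n\lambda),\]
so $d\geq n/(2\lambda)$.

Fix a sufficiently small absolute constant $\sigma$, and apply Theorem~\ref{thm:family} to this signed graph with $2\lambda$ in place of $\lambda$. We obtain a family $\cQ$ of $10^{-3}$-cliques in $U$ with $\sum|Q|^2\geq nd/2$. Two members share at most $4\lambda/\sigma$ vertices, and each member has at least $\theta_0=\sigma^8n/(8\lambda^2)$ vertices. Since $n>\kappa\lambda^5$, we have $\theta_0^2\geq8\lambda n/\sigma$.

Put $X=\sum|Q|$, and let $r_v$ be the number of members of $\cQ$ containing $v$. Then
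\[\frac{X^2}{n}-X\leq\sum_{v\in U}r_v(r_v-1)=\sum_{Q\neq Q'}|Q\cap Q'|\leq\frac{4\lambda}{\sigma}\cdot\frac{X^2}{\theta_0^2}\leq\frac{X^2}{2n}.\]
Hence $X\leq2n$. So some $Q\in\cQ$ satisfies
\[|Q|\geq\frac d4\geq\frac{n}{8\lambda}\geq3L.\]
By Lemmas~\ref{lem:cube} and~\ref{lem:fat}, there is a fat vector $c$ whose support contains at least $L$ vertices of $U$. All of them are adjacent to $u$, and $L>5\lambda^2$. Therefore $c_u\neq0$, contrary to the definition of $U$. This proves \ref{h3}.
\end{proof}

\section{Optimality of the bounds}\label{sec:ex}

The first graph below is a variant of the construction of de Caen \cite{dC}.

\begin{proposition}\label{prop:ex}
Let $\lambda=2^{k-1}+1$, where $k\geq3$. There are graphs $G$ and $G'$ with smallest eigenvalue at least $-\lambda$ satisfying the following conditions:
\begin{enumerate}
\item $G$ has average degree at least $\lambda^4$;
\item $G'$ has a vertex of degree at least $\lambda^5$;
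\item every $\frac14$-clique of $G$ or $G'$ has fewer than $80\lambda^2$ vertices.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $r=4^k$. By \cite{CCKS}, there are $r/2$ orthonormal bases of $\R^r$ such that vectors from different bases have inner product $\pm1/\sqrt r$. Let $\Gamma$ be the Gram matrix of these $N=r^2/2$ vectors $z_v$. Let $D$ be the block diagonal matrix with one all-ones block for each basis. Then
\[A=\tfrac12(J+D+\sqrt r\,\Gamma)-\lambda I\]
is the adjacency matrix of a graph $G$, and $A+\lambda I\succeq J/2$. In particular, the average degree of $G$ is at least $N/2-\lambda\geq\lambda^4$.

Let $A'$ be the adjacency matrix of the disjoint union of $t=(\lambda-1)/2$ copies of $G$. Then $A'+\lambda I\succeq J/(2t)\succeq J/\lambda$. Taking a Schur complement, we see that the cone $G'$ over this union has smallest eigenvalue at least $-\lambda$. Its apex has degree $tN=4(\lambda-1)^5\geq\lambda^5$.

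For a set $Q$ of $q$ vertices of $G$, we have
\[\Big\|\sum_{v\in Q}\Big(z_vz_v^\top-\frac1rI\Big)\Big\|^2=\sum_{u,v\in Q}\Big(\Gamma_{uv}^2-\frac1r\Big)\leq q.\]
So the principal submatrix of $\Gamma$ on $Q$ has largest eigenvalue at most $q/r+\sqrt q$. Hence
\[\allone_Q^\top A\allone_Q\leq\frac q2\Big(q+r+\frac q{\sqrt r}+\sqrt{rq}\Big).\]
The right-hand side is superadditive in $q$. So the same bound, increased by $2q$, holds for every set of $q$ vertices of $G'$. For $r\geq64$ and $q\geq20r$, this is less than $3q^2/4$. Since $20r<80\lambda^2$, the result follows.
\end{proof}

The graph $G$ shows that $\lambda^4$ cannot be replaced by $o(\lambda^4)$ in Theorem~\ref{thm:avg}.

In $G'$, every set in which each vertex has $O(\lambda^2)$ non-neighbors has size $O(\lambda^2)$. Thus $\lceil\lambda\rceil$ such sets cover only $O(\lambda^3)$ neighbors of the apex. So $\lambda^5$ cannot be replaced by $o(\lambda^5)$ in Theorem~\ref{thm:loc}, even if the lower bound on the size of the quasi-cliques is dropped.

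For signed graphs, the best exponent therefore lies between $4$ and $6$ in Theorem~\ref{thm:avg}, and between $5$ and $7$ in Theorem~\ref{thm:loc}. Determining these two exponents remains open.

\end{document}
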